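\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\II}{\mathrm{II}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{Tr}

\title{Sharp Liouville and classification theorems\\ for $-\Delta_m u=u^p|\nabla u|^q$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine all exponents $m>1$, $q\ge 0$, $p\in\R$ for which the equation $-\Delta_m u=u^p|\nabla u|^q$ has a nonconstant positive solution in $\R^n$. Such a solution exists if and only if a radial one does. For $m=2$ this settles the problem left open by Bidaut-V\'eron, Garc\'ia-Huidobro and V\'eron. In the whole nonexistence range we prove the universal estimate $|\nabla u|\le Cu/\dist(\cdot,\partial\Omega)$. On the critical curve we prove a Harnack inequality of Schoen type and show that the known explicit radial functions are the only nonconstant entire solutions. No boundedness, decay or integrability is assumed, and there is no restriction on the dimension.
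\end{abstract}

\section{Introduction}

This paper concerns the positive solutions of
\begin{equation}\label{main}
 -\Delta_m u=u^p|\nabla u|^q\quad\text{in }\Omega\subset\R^n,
\end{equation}
where $\Delta_m u=\dv(|\nabla u|^{m-2}\nabla u)$, $n\ge2$, $m>1$, $q\ge0$ and $p\in\R$. The equation connects the Lane--Emden equation, $q=0$, with the viscous Hamilton--Jacobi equation, $p=0$. Its entire solutions arise as blow-up limits in problems whose reaction term depends on the gradient, so they govern the a priori estimates for such problems.

The two limiting cases are well understood. For $q=0$ there are no entire solutions below the Sobolev exponent, by Gidas and Spruck \cite{GS} and Serrin and Zou \cite{SZ}. At the Sobolev exponent they were classified by Caffarelli, Gidas and Spruck \cite{CGS} for $m=2$, and only recently by Zhang \cite{Z} for all $1<m<n$, after the partial results in \cite{CMR,Ou}. For $p=0$, $m=2$ and $q>1$, entire solutions are constant, by a theorem of Lions \cite{Li}.

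The intermediate case has no variational structure and no conformal invariance. For $m=2$ and $n\ge 3$, Bidaut-V\'eron, Garc\'ia-Huidobro and V\'eron \cite{BGV} showed that nonconstant \emph{radial} entire solutions exist precisely when
\begin{equation}\label{curve}
 q<1\quad\text{and}\quad (n-2)p+(n-1)q\ \ge\ n+\frac{2-q}{1-q},
\end{equation}
and found explicit ones when equality holds. For general solutions they proved a Liouville theorem in a smaller region than the complement of \eqref{curve}, and the optimal range was left open. Ma and Wu \cite{MW} reached the curve in \eqref{curve} for $q\le 1/(n-1)$. The range $q\ge m$, $p\ge0$ is treated in \cite{BV}, following \cite{FPS}. Lu \cite{Lu2} and Liang and Zhang \cite{LZ} have recently obtained further regions for $m=2$ by the Bernstein method, some of them under bounds on the solution. On the critical curve, Dou, Shi, Wu and Zhu \cite{DSWZ} classified solutions for $m=2$ in dimensions $3$, $4$ and $5$, for a range of $q$. To our knowledge both the Liouville problem and the classification problem were open in general, already for the Laplacian.

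We solve both. Define
\begin{equation}\label{pc}
 p_c:=m-1-q+\frac{(m-1)(m-q)^2}{(n-m)(m-1-q)}\quad\text{if } m<n \text{ and } q<m-1,
\end{equation}
and $p_c:=+\infty$ otherwise. For $m=2$, condition \eqref{curve} reads $p\ge p_c$. Our first main result, Theorem \ref{thm:grad}, says that for every $p<p_c$ all solutions of \eqref{main} satisfy
\[
 |\nabla u(x)|\le \frac{C(n,m,p,q)}{\dist(x,\partial\Omega)}\,u(x).
\]
This is the estimate of Cheng and Yau \cite{CY} for harmonic functions. It forces entire solutions to be constant. By Theorem \ref{thm:radial}, both conclusions fail for every $p\ge p_c$.

The second main result, Theorem \ref{thm:class}, concerns $p=p_c$. Every nonconstant entire solution is then of the form
\[
 u(x)=\Big(c_*L^{q-m}+(L|x-z|)^{\frac{m-q}{m-1-q}}\Big)^{-\frac{(n-m)(m-1-q)}{(m-1)(m-q)}},\qquad L>0,\ z\in\R^n,
\]
with the constant $c_*$ given in \eqref{Pi}. The new case of both results is $q>0$. For $q=0$ the arguments give other proofs of the Liouville and classification theorems quoted above.

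Our strategy shares several features with the work of Ara\'ujo and Teixeira \cite{AT} on the singular free boundary problem $F(D^2u)=\gamma u^{\gamma-1}$. They replace $u$ by the power $v$ whose natural growth is linear, and control $v$ by a maximum principle at a contact point, of Ishii--Lions type. They then obtain the sharp rate by a blow-up in which the reaction term disappears and Hopf's principle applies, and they use a radial barrier for nondegeneracy. Our proof for $p=p_c$ has similar steps, with $v=u^{-(m-1)/(n-m)}$. Two differences allow us to reach the exponent $p_c$. First, in the contact argument the power of $u$ is not fixed: it varies from point to point with the scale invariant ratio of reaction to diffusion. Since solutions are smooth away from their critical points, we can compute in the manner of Bernstein. Second, we blow up at points where $|\nabla v|$ is asymptotically maximal. A maximum principle carries this extremality to all larger scales, and this replaces the Pohozaev identity, which is not available here.

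Some other ingredients have precedents. Comparing the gradient with that of a model solution is the idea of \cite{Mo,AX}. For $q=0$ and $m=2$, Lu \cite{Lu1} showed that the Bernstein method can reach the Sobolev exponent. The function $\Pi$ of Section \ref{s:max} reduces for $q=0$ to a power of the $P$-function used in \cite{Ou}. In the absence of reaction, and for $m=2$, it is the quantity in Colding's sharp gradient estimate for Green functions \cite{Co}. The selection of blow-up points is of the standard kind, see \cite{PQS}.

Section \ref{s:id} contains the identity on which everything rests. Section \ref{s:sub} treats $p<p_c$, and Section \ref{s:nd} proves a nondegeneracy property. The last three sections deal with $p=p_c$.

\section{Mathematical set-up}

Because we rescale often, we allow a constant $\lambda>0$ in the equation:
\begin{equation}\label{E}\tag{$E_\lambda$}
 -\Delta_m u=\lambda u^p|\nabla u|^q .
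\end{equation}
A \emph{solution} is a positive function $u\in C^1(\Omega)$ satisfying \eqref{E} in the sense of distributions, with $|\nabla u|^0=1$. The value $\lambda=0$ occurs for blow-up limits and is allowed only where we say so. A point is \emph{regular} if $\nabla u\ne0$ there.

We use three standard facts. A family of $C^1$ functions for which $u$ and $\Delta_m u$ are uniformly bounded is bounded in $C^{1,\gamma}_{\rm loc}$ for some $\gamma>0$, see \cite{DB,To}. Near a regular point the equation is uniformly elliptic with smooth structure, so solutions are $C^\infty$ there. Finally, solutions are $m$-superharmonic, so in a bounded domain they lie above any $m$-harmonic function that is below them on the boundary.

The following notation is fixed for the rest of the paper.
\begin{itemize}
\item $\mu:=m-q$, $\ b:=\frac{m-1}{n-1}$, $\ a:=1-b$, $\ s:=p+1-\mu$.
\item If $\mu>1$, then $\mu':=\frac{\mu}{\mu-1}$. If $m<n$, then $\sigma:=\frac{n-m}{m-1}=\frac ab$. When both hold, \eqref{pc} becomes
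\begin{equation}\label{pc2}
 p_c+1=\frac{\mu(\mu-a)}{a(\mu-1)}=\mu+\frac{\mu\mu'}{\sigma}.
\end{equation}
\item At regular points,
\[
 e:=\frac{\nabla u}{|\nabla u|},\qquad g:=\frac{|\nabla u|}{u},\qquad Z:=\frac{\lambda}{m-1}\,\frac{u^{p+1}}{|\nabla u|^{\mu}} .
\]
For a vector $X$ we write $X_e:=X\cdot e$ and $X^T:=X-X_ee$.
\item $\mathcal A:=I+(m-2)\,e\otimes e$ and $\LL\varphi:=\tr(\mathcal AD^2\varphi)$. The operator $\LL$ is uniformly elliptic.
\item $\II$ is the second fundamental form of the level set of $u$, that is, the restriction of $-De$ to $e^\perp$. Its trace is $H=-\dv e$ and its traceless part is $\II_0$.
\item Constants that depend only on $n,m,p,q$ are called universal. In particular they do not depend on $\lambda$.
\end{itemize}

\section{A differential identity for the gradient}\label{s:id}

We begin with an informal remark. Along a decreasing radial solution, put $\theta=d\log|\nabla u|/d\log u$. The equation says that the level spheres have mean curvature $H=(m-1)g(\theta+Z)$. On the other hand, concentric spheres satisfy $\partial_eH=H^2/(n-1)$. This gives a first order equation $\Q[\theta]=0$ for $\theta$ as a function of $Z$. For a general solution the relation for $H$ becomes an inequality at points of extremal gradient, so functions with $\Q[\theta]>0$ should act as barriers.

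A \emph{profile} is a smooth function $\theta:[0,\infty)\to\R$ of the variable $Z$. We associate with it
\begin{equation}\label{Q}
 \kappa:=\theta+Z,\qquad E:=p+1-\mu\theta,\qquad \Q[\theta]:=b\kappa^2+(1-\theta)\kappa-ZE\kappa'.
\end{equation}
If $E>0$ on $[0,\infty)$, we put
\begin{equation}\label{h}
 h(Z):=\exp\int_0^Z\frac{\theta(0)-\theta(\zeta)}{E(\zeta)}\,\frac{d\zeta}{\zeta},\qquad \alpha(Z):=\frac{E(0)}{E(Z)} .
\end{equation}
If $\theta$ is constant, we put $h\equiv\alpha\equiv1$, whatever the sign of $E$. In either case we define, at regular points,
\[
 W:=\log\Big(h(Z)\,\frac{|\nabla u|}{u^{\theta(0)}}\Big),\qquad X:=\nabla\log|\nabla u|-\theta(Z)\,g\,e .
\]

\begin{proposition}\label{prop:id}
Let $u$ solve \eqref{E} with $\lambda\ge0$. At regular points, $\nabla W=\alpha X$,
\begin{equation}\label{H}
 H=(m-1)(g\kappa+X_e),
\end{equation}
and
\begin{equation}\label{id}
 \LL W=\alpha|\II_0|^2+(m-1)\alpha g^2\Q[\theta]+(m-1)\Gamma g\,\partial_eW+\mathcal N .
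\end{equation}
Here $\Gamma:=\mu Z(1+2\theta')-2a\kappa$ and $|\mathcal N|\le C\alpha^{-2}(\alpha+Z|\alpha'|)\,|\nabla W|^2$, with $C$ universal.
\end{proposition}

\begin{proof}
From the definitions,
\begin{equation}\label{dZ}
 \nabla Z=Z(Eg\,e-\mu X),\qquad \nabla g=g\big((\theta-1)g\,e+X\big).
\end{equation}
The first formula gives $\nabla W=\big(1-\mu(\theta(0)-\theta)/E\big)X=\alpha X$. For constant $\theta$ this is immediate. Next,
\[
 \Delta_mu=|\nabla u|^{m-1}\big((m-1)\partial_e\log|\nabla u|-H\big),\qquad \lambda u^p|\nabla u|^{q-m+1}=(m-1)gZ,
\]
so \eqref{H} is a restatement of the equation.

We have $De=(I-e\otimes e)D^2u/|\nabla u|$. Hence $\partial_ee=(\nabla\log|\nabla u|)^T=X^T$ and $\tr((De)^2)=|\II|^2$. The identity $\partial_e\dv e=\dv(\partial_ee)-\tr((De)^2)$ therefore reads
\[
 \partial_eH+\dv X^T=|\II|^2=|\II_0|^2+\frac{H^2}{n-1}.
\]
We insert \eqref{H} and the relations
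\[
 \dv X^T=\dv X-\partial_eX_e+HX_e,\qquad \partial_eX_e=\langle DX\,e,e\rangle+|X^T|^2 .
\]
The result is
\[
 \tr(\mathcal A\,DX)=|\II_0|^2-(m-2)|X^T|^2+(m-1)\big[b(g\kappa+X_e)^2-(g\kappa+X_e)X_e-\partial_e(g\kappa)\big].
\]
By \eqref{dZ},
\[
 \partial_e(g\kappa)=g^2\big((\theta-1)\kappa+ZE\kappa'\big)+gX_e(\kappa-\mu Z\kappa'),
\]
so the square bracket equals $g^2\Q[\theta]+gX_e(\mu Z\kappa'-2a\kappa)-aX_e^2$. Finally, $\LL W=\alpha\tr(\mathcal A\,DX)+\langle\mathcal A\nabla\alpha,X\rangle$. Since $E\alpha'=\mu\theta'\alpha$, \eqref{dZ} gives
\[
 \langle\mathcal A\nabla\alpha,X\rangle=(m-1)\mu Z\theta'\alpha\,gX_e-\mu Z\alpha'\langle\mathcal AX,X\rangle .
\]
This proves \eqref{id} with
$\mathcal N=-\alpha\big((m-1)aX_e^2+(m-2)|X^T|^2\big)-\mu Z\alpha'\langle\mathcal AX,X\rangle$.
\end{proof}

The identity gives no information at critical points of $u$. We avoid them by using profiles that return to their initial value.

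\begin{definition}
A profile is \emph{closed} if it is constant, or if $E>0$ and $\theta(Z)=\theta(0)$ for all large $Z$.
\end{definition}

For a closed profile, $h$ lies between two positive constants. Thus $e^W$ extends continuously, by the value $0$, to the critical points of $u$.

\begin{lemma}\label{lem:contact}
Let $\theta$ be a closed profile with $\Q[\theta]>0$ on $[Z_0,\infty)$, where $Z_0\ge0$. Let $u$ be a solution in a neighborhood of $\overline{B_R(x_0)}$, and put $\eta:=R^2-|x-x_0|^2$.
\begin{enumerate}
\item[(i)] $e^W$ has no local maximum at a regular point where $Z\ge Z_0$.
\item[(ii)] If $\eta e^W$ has a local maximum at a regular point $\bar x\in B_R(x_0)$ with $Z(\bar x)\ge Z_0$, then $\eta(\bar x)g(\bar x)\le CR$. The constant depends only on $n,m,p,q,\theta,Z_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The profile is eventually constant, so $\Q[\theta]=bZ^2+O(Z)$ at infinity. Hence $\Q[\theta]\ge c(1+Z)^2$ on $[Z_0,\infty)$. For the same reason $\alpha$, $1/\alpha$ and $Z\alpha'$ are bounded, and $|\Gamma|\le C(1+Z)$. By \eqref{id} and Young's inequality,
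\[
 \LL W\ge c\,g^2(1+Z)^2-C|\nabla W|^2\quad\text{wherever } Z\ge Z_0 .
\]
This proves (i). At the point $\bar x$ of (ii) we have $|\nabla W|=|\nabla\log\eta|\le 2R/\eta$ and $\LL W\le-\LL\log\eta\le CR^2/\eta^2$, and (ii) follows.
\end{proof}

\section{Sharp gradient estimates}\label{s:sub}

In this section we construct, for every $p<p_c$, a closed profile with $\theta(0)=1$ and $\Q[\theta]>0$. The building blocks are the affine profiles $\theta_{A,B}(Z):=A-(1-B)Z$. For these $\kappa=A+BZ$, and $\Q[\theta_{A,B}]$ is the polynomial
\begin{equation}\label{QAB}
\begin{split}
 Q_{A,B}(Z)=A(1-aA)&+\big[A(1-aB)+B(1-aA)-B(p+1-\mu A)\big]Z\\
 &+B\big[1-\mu+(\mu-a)B\big]Z^2 .
\end{split}
\end{equation}
We shall also let the parameters depend on $Z$. If $\theta=\mathsf A(Z)-(1-\mathsf B(Z))Z$, with $(\mathsf A,\mathsf B)$ in a fixed bounded set and $Z|\mathsf A'|+Z|\mathsf B'|\le\delta$, then
\begin{equation}\label{slow}
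 \Q[\theta]=Q_{\mathsf A,\mathsf B}(Z)-E\,(Z\mathsf A'+Z^2\mathsf B')\ \ge\ Q_{\mathsf A,\mathsf B}(Z)-C\delta(1+Z)^2 .
\end{equation}
The integral of $dZ/Z$ diverges at both ends. So, however small $\delta$ is, $(\mathsf A,\mathsf B)$ can traverse a given segment while $Z$ ranges over a compact subinterval of any prescribed interval $(0,Z_1)$ or $(Z_1,\infty)$.

\begin{lemma}\label{lem:close}
Let $0<a<1$, $\mu\ge0$, $0<B<1$ and $A_\infty\le A$. Assume that $p+1-\mu A>0$ and $1-\mu+(\mu-a)B>0$. For every $Z_1>0$ there are $Z_2\ge Z_1$ and a profile $\theta$ with $E>0$ such that
\[
 \theta=\theta_{A,B}\ \text{ on }[0,Z_2],\qquad \Q[\theta]>0\ \text{ on }[Z_2,\infty),\qquad \theta=A_\infty\ \text{ for large }Z .
\]
If $A_\infty=A$, then also $\theta\ge\theta_{A,B}$.
\end{lemma}

\begin{proof}
Consider the segment from $(A,B)$ to $(A_\infty,1)$. The factor $1-\mu+(\mu-a)\mathsf B$ is affine in $\mathsf B$ and positive at both ends. So the leading coefficient in \eqref{QAB} has a positive lower bound on the segment. Hence there are $c>0$ and $Z_2\ge Z_1$ such that $Q_{\mathsf A,\mathsf B}(Z)\ge c(1+Z)^2$ on the segment for $Z\ge Z_2$. Traverse the segment within $(Z_2,\infty)$, with $\delta$ small, and use \eqref{slow}. Throughout,
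\[
 E=p+1-\mu\mathsf A+\mu(1-\mathsf B)Z\ge p+1-\mu A>0 .
\]
The last assertion holds because $\mathsf B\ge B$.
\end{proof}

\begin{proposition}\label{prop:profile}
If $p<p_c$, there is a closed profile with $\theta(0)=1$ and $\Q[\theta]>0$ on $[0,\infty)$.
\end{proposition}

\begin{proof}
In \eqref{Q} the dimension enters only through $b$, and $\Q$ is nondecreasing in $b$. If $m\ge n$, we may therefore replace $b$ by any number in $(0,1)$, and $a$ by $1-b$. If in addition $\mu>1$, we take this $a$ so small that $p+1<\mu(\mu-a)/(a(\mu-1))$, and let $p_c$ be defined by the first equality in \eqref{pc2}. So we may assume $0<a<1$.

\medskip
\emph{Case 1: $s\le0$.} Take $\theta\equiv1$. Then $\Q[\theta]=b(1+Z)^2-sZ>0$.

\medskip
\emph{Case 2: $s>0$ and $\mu\ge0$.} We claim that there are $A,B$ with
\[
 1\le A<1/a,\qquad p+1-\mu A>0,\qquad 0<B<1,
\]
for which all three coefficients in \eqref{QAB} are positive. If $\mu\le1$, take $A=1$ and $B>0$ small. If $\mu>1$, put
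\[
 A_0:=\min\Big\{\frac1a,\frac{p+1}{\mu}\Big\}>1,\qquad B_0:=\frac{\mu-1}{\mu-a}\in(0,1).
\]
When $A_0=1/a$, the middle coefficient at $(A_0,B_0)$ equals $B_0(p_c-p)$, by \eqref{pc2}. Otherwise it equals $A_0(1-aB_0)+B_0(1-aA_0)$. It is positive in both cases. So it suffices to take $A$ slightly below $A_0$ and $B$ slightly above $B_0$.

Lemma \ref{lem:close}, with $A_\infty=1$ and $Z_1=1$, now gives a profile with $E>0$ and $\Q>0$. It equals $\theta_{A,B}$ on $[0,1]$ and $1$ for large $Z$. It remains to correct its value at $0$. On the segment from $(1,B)$ to $(A,B)$ the constant coefficient in \eqref{QAB} has a positive lower bound. Thus $Q_{\mathsf A,B}(Z)\ge c(1+Z)^2$ on this segment for $Z$ in some interval $[0,Z_3]$, with $Z_3<1$. We let $\mathsf A$ pass from $1$ to $A$ within $(0,Z_3)$, with $\delta$ small. By \eqref{slow}, $\Q$ stays positive. So does $E$, because $\mathsf A\le A$.

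\medskip
\emph{Case 3: $s>0$ and $\mu<0$.} Now $E=s-|\mu|(1-\theta)$. Let $\varepsilon:=\min\{b,s\}/4$. Choose a smooth, eventually constant $\theta$ such that $\theta(0)=1$, $-1\le\theta'\le0$, $E\ge\varepsilon$, and $\theta'=-1$ as long as $E\ge2\varepsilon$. Then $\kappa\ge1$, $\theta\le1$ and $E\kappa'\le2\varepsilon$. Therefore
\[
 \Q[\theta]\ge b\kappa(\kappa+1-\theta)-2\varepsilon Z\ge b(1+Z)-2\varepsilon Z>0 .
\]
Finally, for very large $Z$ we raise $\theta$ monotonically back to $1$, keeping $Z\theta'\le1$. This only increases $E$. In that range $\Q[\theta]=bZ^2+O(Z)$, with a constant that does not depend on where the modification starts, so $\Q[\theta]$ remains positive.
\end{proof}

\begin{theorem}[Universal gradient estimate and Liouville theorem]\label{thm:grad}
Let $p<p_c$. There is a universal constant $C$ such that every solution of \eqref{E} in $B_R(x_0)$ satisfies
\[
 |\nabla u(x_0)|\le\frac CR\,u(x_0).
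\]
In particular, every solution in $\R^n$ is constant.
\end{theorem}

\begin{proof}
Shrinking $R$ slightly, we may assume that $u$ is a solution near $\overline{B_R(x_0)}$. We may also assume that $x_0$ is regular. Use the profile of Proposition \ref{prop:profile}, for which $C^{-1}g\le e^W\le Cg$. The continuous function $\eta e^W$ attains a positive maximum over the closed ball at some $\bar x$, which is necessarily interior and regular. By Lemma \ref{lem:contact}(ii) with $Z_0=0$,
\[
 R^2g(x_0)\le C\eta(x_0)e^{W(x_0)}\le C\eta(\bar x)g(\bar x)\le CR .
\]
For an entire solution, let $R\to\infty$.
\end{proof}

The range of Theorem \ref{thm:grad} cannot be enlarged. For $m=2$ this is in \cite{BGV}, and the same reduction to a radial Lane--Emden equation works for all $m$.

\begin{theorem}[Sharpness]\label{thm:radial}
If $p\ge p_c$, then \eqref{main} has a nonconstant radial solution in $\R^n$.
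\end{theorem}

\begin{proof}
Here $m<n$ and $\mu>1$. Put $\omega:=\frac{\mu-1}{m-1}$ and $\nu:=1+(n-1)\omega$. Then $\nu-\mu=(\mu-1)\sigma>0$ and $p_c+1=\nu\mu/(\nu-\mu)$. Since $(r^{n-1}|V'|^{m-1})^\omega=r^{\nu-1}|V'|^{\mu-1}$, a radial function $V$ with $V'<0$ solves \eqref{main} for $r>0$ if and only if
\[
 \big(r^{\nu-1}|V'|^{\mu-1}\big)'=\omega r^{\nu-1}V^p .
\]
The contraction principle gives a local solution of
\[
 V(r)=1-\int_0^r\Big(\omega t^{1-\nu}\int_0^t\tau^{\nu-1}V(\tau)^p\,d\tau\Big)^{\frac1{\mu-1}}dt .
\]
It is $C^1$, it has $V'(0)=0$ and $V'<0$ for $r>0$, and it continues as long as it is positive. The function
\[
 \mathcal P(r):=r^\nu\Big(\frac{\mu-1}{\mu}|V'|^\mu+\frac{\omega}{p+1}V^{p+1}\Big)-\frac{\nu-\mu}{\mu}\,r^{\nu-1}V|V'|^{\mu-1}
\]
vanishes at $0$ and satisfies
\[
 \mathcal P'=\omega\Big(\frac\nu{p+1}-\frac{\nu-\mu}\mu\Big)r^{\nu-1}V^{p+1}\le0 .
\]
At a first zero of $V$ we would have $\mathcal P>0$. So $V$ is global and positive. Its flux through small spheres tends to $0$, so $V(|x|)$ is a weak solution across the origin.
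\end{proof}

\section{Nondegeneracy at regular points}\label{s:nd}

When $q>0$, every constant is a solution, so there is no universal bound on $u$ itself. For $q<m-1$, however, a solution which is large at a regular point must decay quickly nearby. This follows by comparison with a radial barrier.

\begin{lemma}[Nondegeneracy]\label{lem:nd}
Let $q<m-1$ and let $u$ be a solution near $\overline{B_r(x_0)}$. If $x_0$ is regular, then
\[
 \lambda\min_{\overline{B_r(x_0)}}u^p\le C\,r^{-\mu}u(x_0)^{\mu-1},
\]
with $C$ universal.
\end{lemma}

\begin{proof}
Let $\beta:=u(x_0)r^{-\mu'}$ and $\psi:=\beta|x-x_0|^{\mu'}$. On $\partial B_r(x_0)$ we have $u+\psi>u(x_0)$. At $x_0$, the function $u+\psi$ equals $u(x_0)$ and has nonzero gradient. So it attains its minimum at an interior point $\bar x\ne x_0$. There $\nabla u=-\nabla\psi\ne0$ and $D^2u\ge-D^2\psi$. Consequently, at $\bar x$,
\[
 \lambda u^p|\nabla\psi|^q=-\Delta_mu\le\Delta_m\psi=C\beta^{\mu-1}|\nabla\psi|^q,
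\]
where the last equality uses $(\mu'-1)(m-1-q)=1$. Since $\beta^{\mu-1}=u(x_0)^{\mu-1}r^{-\mu}$, the lemma follows.
\end{proof}

\begin{corollary}\label{cor:univ}
Let $p<p_c$ and let $u$ solve \eqref{E} in $B_R(x_0)$. Then
\[
 \sup_{B_{R/2}(x_0)}u\le C\inf_{B_{R/2}(x_0)}u .
\]
If moreover $q<m-1$ and $x_0$ is regular, then $\lambda u(x_0)^{p+q-m+1}\le CR^{q-m}$. The constants are universal.
\end{corollary}

\begin{proof}
Theorem \ref{thm:grad} gives $|\nabla\log u|\le C/R$ in $B_{R/2}(x_0)$. This proves the first claim. The second then follows from Lemma \ref{lem:nd} with $r=R/2$.
\end{proof}

\section{Maximum principles at the critical exponent}\label{s:max}

From now on $m<n$, $q<m-1$ and $p=p_c$. We work with
\[
 v:=u^{-1/\sigma},
\]
which we also call a solution. It satisfies
\begin{equation}\label{veq}
 v\,\Delta_mv=(n-1)|\nabla v|^m+\lambda\sigma^{1-\mu}v^{-\mu'}|\nabla v|^q ,
\end{equation}
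and
\begin{equation}\label{gZ}
 g=\sigma\frac{|\nabla v|}{v},\qquad e=-\frac{\nabla v}{|\nabla v|},\qquad Z=\frac{\lambda}{(m-1)\sigma^\mu}\,v^{-\mu'}|\nabla v|^{-\mu}.
\end{equation}

Fix $A:=1/a=1+1/\sigma$ and $B:=(\mu-1)/(\mu-a)$, and let $\theta_*:=\theta_{A,B}$. All three coefficients in \eqref{QAB} now vanish, so $\Q[\theta_*]=0$. The functions associated with $\theta_*$ are
\[
 \kappa_*=A(1+aBZ),\qquad E_*=\frac{\mu'}{\sigma}(1+aBZ),\qquad h_*=(1+aBZ)^{1/\mu}.
\]
The corresponding $e^W$ equals $\sigma\Pi$, where $\Pi:=|\nabla v|\,h_*(Z)$, that is,
\begin{equation}\label{Pi}
 \Pi=\big(|\nabla v|^\mu+\lambda c_*v^{-\mu'}\big)^{1/\mu},\qquad c_*:=\frac{(m-1-q)\,\sigma^{1-\mu}}{n(m-1)-(n-1)q}.
\end{equation}
This formula defines $\Pi$ as a continuous function at all points. We shall use the two-parameter scaling
\begin{equation}\label{scale}
 \tilde v(x):=\frac{v(x_0+rx)}{Lr},\qquad \tilde\lambda=\lambda L^{-\mu}(Lr)^{-\mu'},\qquad \tilde\Pi(x)=\frac{\Pi(x_0+rx)}{L}.
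\end{equation}

We first identify the solutions for which $\Pi$ has a maximum at a regular point. Zeros of $v$ are allowed, since they appear in blow-up limits.

\begin{proposition}[Rigidity]\label{prop:rigid}
Let $D$ be a ball or $\R^n$. Let $v\ge0$ be continuous in $D$ and a solution in $\{v>0\}$, with $\lambda\ge0$. Suppose that $\Pi\le L$ at all regular points of $\{v>0\}$, with equality at one of them. Then, for some $z\in\R^n$,
\[
 v^{\mu'}=\lambda c_*L^{-\mu}+(L|x-z|)^{\mu'}\quad\text{in }D .
\]
\end{proposition}

\begin{proof}
By \eqref{scale} we may take $L=1$. Let $U$ be the component of the open set $\{v>0,\ \nabla v\ne0\}$ that contains the maximum point. By \eqref{id} for $\theta_*$, locally in $U$ we have $\LL W\ge-C|\nabla W|$. Hopf's strong maximum principle gives $\Pi\equiv1$ in $U$. Hence $X=0$ in $U$, and then \eqref{id} gives $\II_0=0$.

In $U$ define $w:=(v^{\mu'}-\lambda c_*)^{1/\mu'}$, which is positive. The relation $\Pi=1$ means that $|\nabla v|=(w/v)^{\mu'-1}$. Therefore $\nabla w=-e$, a unit vector. It also means that $1+aBZ=|\nabla v|^{-\mu}$. Since $(m-1)\sigma A=n-1$, \eqref{H} gives
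\[
 H=(m-1)g\kappa_*=(n-1)\frac{|\nabla v|^{1-\mu}}{v}=\frac{n-1}{w}.
\]
It follows that $D^2w=(I-e\otimes e)/w$, that is, $D^2(w^2/2)=I$. Together with $|\nabla w|=1$, this yields $w=|x-z|$ in $U$ for some $z$.

The formula for $v$ thus holds in $U$. At a point of $\partial U\cap D$, either $v=0$ or $\nabla v=0$. By continuity and the formula, such a point can only be $z$. As $D\setminus\{z\}$ is connected, it is contained in $U$.
\end{proof}

The profile $\theta_*$ is neither closed nor strict. No closed profile with $\Q>0$ on all of $[0,\infty)$ is to be expected, in view of Theorem \ref{thm:radial}. But we can approximate $\theta_*$ if we give up strictness near $Z=0$.

\begin{lemma}\label{lem:approx}
Given $0<Z_0<Z_1$ and $\varepsilon>0$, there is a closed profile $\theta$ with $\theta(0)=A$ such that
\[
 \Q[\theta]>0\ \text{ on }[Z_0,\infty),\qquad h\le e^\varepsilon h_*\ \text{ on }[0,\infty),\qquad h\ge e^{-\varepsilon}h_*\ \text{ on }[0,Z_1].
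\]
\end{lemma}

\begin{proof}
Writing $\Q[\theta]=\kappa(1+Z-a\kappa)-ZE\kappa'$, we find for smooth $\chi$ and $\tau\in\R$ that
\[
 \Q[\theta_*+\tau\chi]=\tau\,\mathcal D\chi+\tau^2(\mu Z\chi\chi'-a\chi^2),
\]
where
\[
 \mathcal D\chi:=(1+Z-2a\kappa_*+\mu BZ)\chi-ZE_*\chi'.
\]
For $\chi(Z)=Z$ one computes $\mathcal D\chi=(\mu-1)Z^2-(1+E_*(0))Z$. This is positive on $[Z_3,\infty)$ for some $Z_3>Z_1$. Extend it to a smooth positive function $f$ on $(0,\infty)$. Solve the linear equation $\mathcal D\chi=f$ on $(0,\infty)$ with $\chi(Z)=Z$ for $Z\ge Z_3$. Then multiply $\chi$ by a cutoff function which vanishes near $0$ and equals $1$ on $[Z_0/2,\infty)$.

For small $\tau>0$, the profile $\theta_*+\tau\chi$ has $E>0$ everywhere and $\Q>0$ on $[Z_0,\infty)$. It equals $\theta_{A,B+\tau}$ on $[Z_3,\infty)$, and $1-\mu+(\mu-a)(B+\tau)>0$. We close it beyond $Z_3$ by Lemma \ref{lem:close}, with $A_\infty=A$, and call the result $\theta$.

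On $[0,Z_3]$ we have $\log(h/h_*)=O(\tau)$. On $[Z_3,\infty)$ we have $\theta\ge\theta_*$. The quotient $(A-\theta)/(p+1-\mu\theta)$ is decreasing in $\theta$, so $h/h_*$ is nonincreasing there, by \eqref{h}. It suffices to take $\tau$ small.
\end{proof}

For such a profile, $e^W=\sigma\Pi_h$, where $\Pi_h:=|\nabla v|\,h(Z)$ at regular points and $\Pi_h:=0$ elsewhere.

\begin{proposition}[Maximum principle]\label{prop:max}
Let $v$ be a solution near a closed ball $\overline D$. Then $\Pi(x_0)\le\max_{\partial D}\Pi$ for every regular point $x_0\in D$.
\end{proposition}

\begin{proof}
Since $v$ and $\nabla v$ are bounded in $\overline D$, \eqref{gZ} shows that $Z\ge Z_0>0$ at all regular points of $\overline D$. Apply Lemma \ref{lem:approx} with this $Z_0$, some $Z_1>Z(x_0)$, and any $\varepsilon>0$. By Lemma \ref{lem:contact}(i), the continuous function $\Pi_h$ attains its positive maximum on $\partial D$. Thus
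\[
 e^{-\varepsilon}\Pi(x_0)\le\Pi_h(x_0)\le\max_{\partial D}\Pi_h\le e^\varepsilon\max_{\partial D}\Pi .
\]
Let $\varepsilon\to0$.
\end{proof}

The next lemma shows that the reaction term is negligible at points where $|\nabla v|$ is almost maximal over a large ball.

\begin{lemma}\label{lem:small}
Given $0<\lambda_0<\lambda_1$, there are $\varepsilon,\rho>0$ with the following property. If $\lambda\in[\lambda_0,\lambda_1]$, no solution in a neighborhood of $\overline{B_\rho}$ satisfies
\[
 v(0)=|\nabla v(0)|=1\quad\text{and}\quad|\nabla v|\le e^\varepsilon\ \text{ in }B_\rho .
\]
\end{lemma}

\begin{proof}
By \eqref{gZ}, such a solution has $Z(0)\in[Z^-,Z^+]$, where $Z^\pm>0$ depend only on $\lambda_0$, $\lambda_1$ and universal constants. Define $\varepsilon$ and $Z_0$ by $h_*(Z^-)=e^{5\varepsilon}$ and $h_*(Z_0)=e^\varepsilon$. Take the profile of Lemma \ref{lem:approx} with $Z_1=Z^+$. The constants below do not depend on $\rho$ or $v$.

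We have $\Pi_h(0)\ge e^{4\varepsilon}$. Let $\bar x$ maximize $(1-|x|^2/\rho^2)\Pi_h$ over $\overline{B_\rho}$, so that
\[
 (1-|\bar x|^2/\rho^2)\,\Pi_h(\bar x)\ge e^{4\varepsilon}.
\]
Where $Z\le Z_0$ we have $\Pi_h\le e^{3\varepsilon}$. Hence $Z(\bar x)>Z_0$. Since $h$ and $|\nabla v|$ are bounded, we also get $|\nabla v(\bar x)|\ge c$ and $1-|\bar x|^2/\rho^2\ge c$. By \eqref{gZ}, the bounds $Z(\bar x)>Z_0$, $|\nabla v(\bar x)|\ge c$ and $\lambda\le\lambda_1$ give $v(\bar x)\le C$. Therefore $g(\bar x)\ge c$. Lemma \ref{lem:contact}(ii) now yields $c\rho^2\le C\rho$, which is false for large $\rho$.
\end{proof}

\section{Lipschitz estimate and Harnack inequality}\label{s:lip}

We now prove that $v$ satisfies an interior Lipschitz estimate, uniformly in $\lambda$. We shall repeatedly use the following compactness fact. Suppose that $v_j$ are uniformly Lipschitz solutions, with coefficients $\lambda_j\to0$, which converge locally uniformly to $w$. On compact subsets of $\{w>0\}$, the functions $u_j=v_j^{-\sigma}$ are bounded and $\Delta_mu_j\to0$ uniformly. So there the convergence is in $C^1$, the limit $w$ is a solution with $\lambda=0$, and the functions $\Pi$ of $v_j$ converge to $|\nabla w|$.

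The main step says that an almost maximal slope at one point forces linear growth at every larger scale.

\begin{proposition}[Persistence of linear growth]\label{prop:persist}
Let $v_j$ be solutions in $B_{\rho_j}$, with arbitrary coefficients $\lambda_j>0$. Suppose that $\rho_j\to\infty$, the value $\rho_j=\infty$ being allowed, and that
\[
 v_j(0)=|\nabla v_j(0)|=1,\qquad \sup_{B_{\rho_j}}|\nabla v_j|\to1 .
\]
Then, for all large $j$,
\[
 v_j(x)\ge|x|/2\quad\text{whenever}\quad 4\le|x|<\rho_j/2 .
\]
\end{proposition}

\begin{proof}
Suppose that the conclusion fails along a subsequence, which we refine freely. For large $j$ we have $1/2\le v_j\le3/2$ in $B_{1/4}$, so Lemma \ref{lem:nd} shows that $\lambda_j$ is bounded. Lemma \ref{lem:small} then gives $\lambda_j\to0$. We may assume that $v_j\to v_\infty$ locally uniformly in $\R^n$. The limit satisfies $|\nabla v_\infty|\le1$ and $v_\infty(0)=|\nabla v_\infty(0)|=1$. By Proposition \ref{prop:rigid} with $\lambda=0$, $v_\infty=|x-z|$ with $|z|=1$. In particular $v_\infty\ge3|x|/4$ for $|x|\ge4$.

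By continuity there are radii $r_j\in(4,\rho_j/2)$ with $\min_{\partial B_{r_j}}v_j=r_j/2$, and necessarily $r_j\to\infty$. The functions $w_j(x):=v_j(r_jx)/r_j$ are solutions in $B_2$, with coefficients $\lambda_jr_j^{-\mu'}\to0$. We may assume that they converge to some $w$, and then
\[
 w(0)=0,\qquad|\nabla w|\le1,\qquad\min_{\partial B_1}w=\tfrac12 .
\]
Let $\Pi_j$ be the function \eqref{Pi} of $w_j$. The origin is regular for $w_j$, so Proposition \ref{prop:max} gives
\[
 \max_{\partial B_1}\Pi_j\ge\Pi_j(0)\ge|\nabla w_j(0)|=1 .
\]
Since $w>0$ near $\partial B_1$, we can pass to the limit and find a point of $\partial B_1$ where $|\nabla w|=1$. By Proposition \ref{prop:rigid}, $w=|x-z'|$ in $B_2$ for some $z'$. Now $w(0)=0$ forces $z'=0$, which contradicts $\min_{\partial B_1}w=\frac12$.
\end{proof}

\begin{theorem}[Uniform Lipschitz estimate]\label{thm:lip}
Let $p=p_c$. There is a universal constant $C$ such that, for every solution of \eqref{E} in $B_R(x_0)$, the function $v=u^{-1/\sigma}$ satisfies
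\[
 |\nabla v(x_0)|\le\frac CR\sup_{B_R(x_0)}v .
\]
\end{theorem}

\begin{proof}
If this is false, \eqref{scale} gives solutions $v_j$ near $\overline{B_1}$ such that $v_j\le1$ and
\[
 S_j:=\max_{\overline{B_1}}\,(1-|x|)\,|\nabla v_j(x)|\to\infty .
\]
Let $x_j$ be a maximum point. Put $d_j:=1-|x_j|$, $L_j:=|\nabla v_j(x_j)|=S_j/d_j$ and $t_j:=v_j(x_j)\le1$. In the ball of center $x_j$ and radius $d_jS_j^{-1/2}$ we have $|\nabla v_j|\le L_j/(1-S_j^{-1/2})$. Therefore
\[
 \tilde v_j(y):=\frac1{t_j}\,v_j\Big(x_j+\frac{t_j}{L_j}\,y\Big)
\]
satisfies the hypotheses of Proposition \ref{prop:persist}, with $\rho_j:=S_j^{1/2}/t_j$. So $\tilde v_j\ge\rho_j/8$ on $\partial B_{\rho_j/4}$ for large $j$. But $\tilde v_j\le1/t_j=\rho_jS_j^{-1/2}$, a contradiction.
\end{proof}

Combined with nondegeneracy, this gives an inequality of Schoen type. For $q=0$ it is the estimate of \cite{Z} at regular points.

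\begin{corollary}[Harnack inequality]\label{cor:schoen}
Let $p=p_c$ and let $u$ solve \eqref{main} in $B_R(x_0)$. If $x_0$ is regular, then
\[
 u(x_0)\Big(\inf_{B_R(x_0)}u\Big)^{m-1-q}\le C\,R^{-\frac{(n-m)(m-1-q)}{m-1}},
\]
with $C$ universal.
\end{corollary}

\begin{proof}
We may assume that $M:=\sup_{B_R(x_0)}v$ is finite. By Theorem \ref{thm:lip}, $|\nabla v|\le CM/R$ in $B_{R/2}(x_0)$. So $u$ is comparable to $u(x_0)$ in the ball of radius $r:=cR\,v(x_0)/M$, for a small universal $c$. Lemma \ref{lem:nd} gives $u(x_0)^sr^\mu\le C$. By \eqref{pc2}, $\sigma s=\mu\mu'=\mu+\mu'$, so this reads $v(x_0)^{-\mu'}\le C(M/R)^\mu$. Raise both sides to the power $\sigma/\mu'$.
\end{proof}

\section{Classification of entire solutions}

The Lipschitz estimate makes $\nabla v$ globally bounded for any entire solution. We shall deduce that $v$ is asymptotic to a cone, and then that $\Pi$ attains its supremum.

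\begin{theorem}[Classification]\label{thm:class}
Let $1<m<n$, $0\le q<m-1$ and $p=p_c$. The nonconstant solutions of \eqref{main} in $\R^n$ are exactly the functions
\begin{equation}\label{bubble}
 u(x)=\Big(c_*L^{-\mu}+(L|x-z|)^{\mu'}\Big)^{-\sigma/\mu'},\qquad L>0,\ z\in\R^n .
\end{equation}
\end{theorem}

\begin{proof}
If $v^{\mu'}=\lambda c_*+r^{\mu'}$ with $r=|x|$, then $v'=(r/v)^{\mu'-1}$ and
\[
 v\Delta_mv-(n-1)(v')^m=\Big(n-1+\frac{m-1}{\mu-1}\Big)\lambda c_*v^{-\mu'}(v')^q .
\]
By the choice of $c_*$ this is \eqref{veq}. In view of \eqref{scale}, the functions \eqref{bubble} are solutions. Conversely, let $u$ be a nonconstant entire solution.

\medskip
\emph{Step 1: $v$ is globally Lipschitz.} Let $c:=\min_{\partial B_1}u$. Compare $u$ with the $m$-harmonic function $c(|x|^{-\sigma}-R^{-\sigma})$ in $B_R\setminus B_1$, and let $R\to\infty$. This gives $u\ge c|x|^{-\sigma}$ for $|x|\ge1$, hence $v\le C(1+|x|)$. Theorem \ref{thm:lip}, with $R\to\infty$, shows that $L:=\sup|\nabla v|$ is finite, and $L>0$. We divide $v$ by $L$, which changes the coefficient to some $\lambda>0$. From now on $\sup|\nabla v|=1$.

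\medskip
\emph{Step 2: $v$ is asymptotically conical.} Choose $x_j$ with $|\nabla v(x_j)|\to1$, and put $r_j:=v(x_j)/|\nabla v(x_j)|$. Proposition \ref{prop:persist} applies to $v(x_j+r_jy)/v(x_j)$, with $\rho_j=\infty$. Using it for a single large $j$, we obtain $v(x)\ge c|x|$ for all large $|x|$. It follows from \eqref{Pi} that $\limsup_{|x|\to\infty}\Pi\le1$. Proposition \ref{prop:max}, applied in large balls, then gives
\begin{equation}\label{le1}
 \Pi\le1\quad\text{at every regular point}.
\end{equation}
It also gives $\max_{\partial B_R}\Pi\ge\Pi(x_j)\ge|\nabla v(x_j)|$ for $R>|x_j|$. Hence $\max_{\partial B_R}\Pi\to1$ as $R\to\infty$.

Let $w$ be any subsequential limit of $v(Rx)/R$ as $R\to\infty$. Then $w(0)=0$, $w\ge c|x|$ and $|\nabla w|\le1$. Moreover, $w$ is a solution with $\lambda=0$ away from the origin, and $|\nabla w|=1$ somewhere on $\partial B_1$. By Proposition \ref{prop:rigid}, $w=|x|$. The convergence is in $C^1$ near $\partial B_1$, so as $|x|\to\infty$,
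\begin{equation}\label{asym}
 \frac{v}{|x|}\to1,\qquad\nabla v-\frac{x}{|x|}\to0,\qquad Z\to0,\qquad\Pi\to1 .
\end{equation}
In particular, all points far from the origin are regular.

\medskip
\emph{Step 3: $\Pi$ attains the value $1$ at a regular point.} We use \eqref{id} for the profile $\theta_*$, with $W=\log\Pi$ up to an additive constant. Below, $o(1)$ refers to $|x|\to\infty$. By \eqref{gZ} and \eqref{asym},
\[
 \Gamma=-2+o(1),\qquad(m-1)g=\frac{n-m+o(1)}{|x|},\qquad e=-\frac x{|x|}+o(1),
\]
and $|\mathcal N|\le C|\nabla W|^2$ for large $|x|$.Suppose that $\log\Pi-\varepsilon\log|x|$, with $\varepsilon>0$, has a local maximum at a point $x$ far from the origin. There $\nabla W=\varepsilon x/|x|^2$, so \eqref{id} gives
\[
 \LL W\ge\frac{\varepsilon}{|x|^2}\big(2(n-m)+o(1)-C\varepsilon\big).
\]
On the other hand, at a local maximum,
\[
 \LL W\le\varepsilon\,\LL\log|x|=\frac{\varepsilon}{|x|^2}\big(n-m+o(1)\big).
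\]
The terms $o(1)$ do not depend on $\varepsilon$, and $n>m$. So there are $R_0$ and $\varepsilon_0$ such that all points with $|x|\ge R_0$ are regular, and no such local maximum exists in $\{|x|>R_0\}$ when $\varepsilon<\varepsilon_0$.

The function $\log\Pi-\varepsilon\log|x|$ tends to $-\infty$ at infinity. Its maximum over $\{|x|\ge R_0\}$ is therefore attained on $\partial B_{R_0}$. Letting $\varepsilon\to0$ and using \eqref{asym}, we get
\[
 \max_{\partial B_{R_0}}\Pi=\sup_{|x|\ge R_0}\Pi\ge1 .
\]
Thus equality holds in \eqref{le1} at a regular point. Proposition \ref{prop:rigid} gives $v^{\mu'}=\lambda c_*+|x-z|^{\mu'}$ in $\R^n$. Undoing the normalization of Step 1, we arrive at \eqref{bubble}.
\end{proof}

\end{document}
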